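# MINIMAX OPTIMALITY OF THE STOPPED EM ALGORITHM FOR MIXING DENSITIES

Claude

*Autonomous unpublished manuscript*

A mixing density can be estimated by running the EM algorithm from a flat initial guess and stopping it before convergence. In imaging this is known as the Richardson–Lucy method. We prove that this estimator, with no smoothing or penalization, is minimax optimal in three classical settings. For mixtures of power series distributions it satisfies a Kullback–Leibler oracle inequality with leading constant one. This gives the optimal rate and, for Poisson mixtures, the optimal constant. For deconvolution on the $d$-dimensional torus with a positive kernel of smoothing order $\beta>d$, it attains the minimax rate $n^{-2\alpha/(2\alpha+2\beta+d)}$ over Sobolev balls of log-densities of every order $\alpha>d/2$, and the stopping time can be chosen from the data. It is also rate optimal for supersmooth kernels. In addition, we show that for all bounded kernels the noise-free iterates converge strongly, and not only weakly.

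**1. Introduction.** Consider probability densities $(\pi_\theta)_{\theta\in\Theta}$ with respect to a $\sigma$-finite measure $\zeta$ on a space $\mathcal X$, and a known probability measure $\nu$ on $\Theta$. Every density $g$ with respect to $\nu$ generates a mixture

$$\pi_g(x)=\int\pi_\theta(x)g(\theta)\,\nu(d\theta).$$

We observe an i.i.d. sample $X_1,\dots,X_n$ from $\pi_f$ and want to recover the mixing density $f$. The EM algorithm for this problem is

$$\hat f_0=1,\qquad \hat f_{t+1}(\theta)=\hat f_t(\theta)\,\frac1n\sum_{i=1}^n\frac{\pi_\theta(X_i)}{\pi_{\hat f_t}(X_i)}.\tag{1}$$

It was introduced by Richardson [24] and Lucy [20], and is the basic reconstruction method of emission tomography [28]. As $t\to\infty$, the iterates approach the nonparametric maximum likelihood estimator (NPMLE), which is discrete [7, 19]. In practice the algorithm is therefore stopped early, as Laird and Louis [16] proposed for mixtures. Our question is whether this produces an optimal estimator of $f$.

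The benchmarks are well known. For mixtures of discrete distributions, rates were obtained by Zhang [29] and Hengartner [12]. Roueff and Rydén [25] proved that a projection estimator is rate optimal for power series mixtures and asymptotically efficient for Poisson mixtures. They also pointed out that likelihood methods had no comparable theory. For deconvolution, optimal rates go back to Fan [10], and stopped linear iterations attain them [3]. All these estimators are linear in the empirical distribution once their tuning parameter is fixed.

The NPMLE is now known to estimate the *mixture* density $\pi_f$ optimally in the Poisson and Gaussian models [13, 14]. To estimate $f$, one usually smooths the NPMLE [18] or inserts a smoothing step into the iteration [9, 27]. Less is known about (1) itself. The likelihood increases along the iterations and converges at rate $1/t$ [1, 8, 21]. Resmerita, Engl and Iusem [23] proved weak convergence of the iterates and studied stopping rules under boundedness assumptions; see also [22]. Rates are available for the entropic Landweber and dual gradient methods [6, 15], which are different algorithms. We know of no earlier result showing that (1) attains a minimax rate for $f$.

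We prove such results for power series mixtures (Theorem 2 and Corollary 1), for ordinary smooth deconvolution (Theorem 3 and Corollary 2) and for supersmooth deconvolution (Theorem 4). The new part is the upper bounds. The matching lower bounds use standard constructions.

The difficulty is that (1) is nonlinear, starts far from $f$, and must run for a number of steps polynomial in $n$. We write the logarithm of an iterate as the sum of a linear image of the accumulated residuals and a remainder. The remainder is quadratic in the residuals, and an entropy inequality keeps it bounded in a space of smooth functions. This suffices when the rates are logarithmic. For polynomial rates, we show that the iterates enter a small Sobolev neighborhood of $f$, in which the algorithm behaves like a linear iteration.

Section 2 treats general mixands, Section 3 power series mixtures and Section 4 deconvolution. Section 5 lists questions that remain open. The Appendix recalls some Sobolev estimates.

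We close with some notation. We write $\pi=\pi_f$, assumed positive, and put $\|h\|_\pi^2=\int h^2\pi\,d\zeta$. As in [25], $\Pi h(\theta)=\int h\pi_\theta\,d\zeta$, so that $\int g\,\Pi h\,d\nu=\int h\pi_g\,d\zeta$. The empirical distribution is $P_n$. For nonnegative functions on either space, let

$$K(f,g)=\int\big(f\log(f/g)-f+g\big).$$

For densities this is the Kullback–Leibler divergence. It dominates the squared Hellinger distance and half the squared $L^1$ distance. The symbols $\lesssim$, $c$ and $C$ involve constants that may depend on the mixands and on the fixed parameters of a statement, but not on $n$, $t$, $m$ or the member $f$ of the class considered.

**2. General mixands.** Let $p$ be a probability density on $\mathcal X$. The *run driven by $p$* is the sequence of densities $g_0=1$, $g_{t+1}=g_tw_t$, where

$$q_t=\pi_{g_t},\qquad r_t=p/q_t-1,\qquad w_t=1+\Pi r_t .$$

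If $\mathcal X$ is discrete and $p$ is the empirical mass function, then $g_t=\hat f_t$. If $p=\pi$, we write $f_t$ for $g_t$ and speak of the *noise-free iterates*. In all cases we put $D_t=K(f,g_t)$ and $e_t^2=K(\pi,q_t)$. Taking logarithms gives

$$\log g_t=\Pi\rho_t+\Psi_t,\qquad \rho_t=\sum_{j<t}r_j,\qquad \Psi_t=\sum_{j<t}(\log w_j-w_j+1).\tag{2}$$

Two elementary inequalities will be used repeatedly. By Jensen's inequality, every density $g$ satisfies

$$\int f\log\Pi(\pi/\pi_g)\,d\nu\ge K(\pi,\pi_g).\tag{3}$$

If $v$ and $\log g$ are bounded, then $e^v\ge g+g(v-\log g)$ gives

$$K(f,g)\le K(f,e^v)+\int(\log g-v)(g-f)\,d\nu.\tag{4}$$

For the noise-free iterates we have the classical relations [8, 21]

$$D_t-D_{t+1}\ge e_t^2,\qquad e_t^2-e_{t+1}^2\ge K(f_{t+1},f_t).\tag{5}$$

The first is (3). For the second, note that $q_{t+1}(x)/q_t(x)$ is the mean of $w_t$ under the density $\pi_\theta(x)f_t(\theta)/q_t(x)$. Apply Jensen's inequality to its logarithm and integrate against $\pi$.

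Suppose that $K(f,1)<\infty$. Let $\mathcal G$ be the set of densities $g$ with $K(f,g)\le K(f,1)+1$, and put $\lambda_g=\max(\pi_g/\pi,\pi/\pi_g)$. We introduce the following assumption.

(A1) There is a constant $B$ such that $\|\lambda_g-1\|_\pi^2\le B\,K(\pi,\pi_g)$ for all $g\in\mathcal G$.

THEOREM 1. *Under* (A1), *the noise-free iterates converge in $L^1(\nu)$ to a density $f_\infty$ with $\pi_{f_\infty}=\pi$, and $K(f_\infty,f_t)\to0$. In particular, $K(f,f_t)\to0$ if $f$ is identifiable.*

REMARK. Assumption (A1) holds whenever the kernel is bounded in the sense that $\pi_\theta\le B'\pi$ for all $\theta$. Indeed, then $\pi_g\le B'\pi$, and Jensen's inequality gives

$$\log(\pi_g/\pi)\ge-B'\int f\log^+(f/g)\,d\nu\ge-B'\big(K(f,g)+1\big).$$

Thus $\lambda_g$ is bounded on $\mathcal G$, and $\pi(\lambda_g-1)^2\lesssim(\sqrt\pi-\sqrt{\pi_g})^2$.

PROOF OF THEOREM 1. We use a Cauchy argument in the spirit of Hanke, Neubauer and Scherzer [11]. By (5), every $f_t$ lies in $\mathcal G$, and $(e_t^2)$ is nonincreasing and summable. Since $\log w_j\le\Pi r_j$ and $\int q_jr_j\,d\zeta=0$, for $s<t$ we have

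$$K(f_t,f_s)\le\sum_{j=s}^{t-1}\int(q_t-q_j)r_j\,d\zeta\le B\sum_{j=s}^{t-1}(e_t+e_j)e_j\le2B\sum_{j\ge s}e_j^2 .$$

The second inequality follows from the Cauchy–Schwarz inequality and (A1). Hence $(f_t)$ is Cauchy in $L^1(\nu)$. Its limit satisfies $\pi_{f_\infty}=\pi$ because $e_t\to0$. By lower semicontinuity, the displayed bound also holds for $K(f_\infty,f_s)$. □

The next lemma turns (2)–(4) into rates.

LEMMA 1. *Let $B,J>0$ and $\Delta,\delta\ge0$. Suppose that nonnegative numbers $D_t$ and $y_t$ satisfy $D_0\le B$ and, for $0\le t<T$,*

$$D_{t+1}\le D_t-y_t^2/2+\delta,\qquad D_t\le\Delta+By_t\Big(J+\sum_{j<t}y_j\Big).\tag{6}$$

*Then $D_T\le\Delta+T\delta+C(J^2/T)^c$, where $c,C>0$ depend only on $B$.*

PROOF. Put $z_t=D_t-t\delta-\Delta$, $Y_t=J+\sum_{j<t}y_j$ and $\epsilon=1/(2B)$. Then $z_{t+1}\le z_t-y_t^2/2$ and $z_t\le By_tY_t$. We may assume that $z_T>0$, so that all $z_t$ are positive. It follows that

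$$z_{t+1}\le z_t(1-\epsilon y_t/Y_t)\le z_t(Y_t/Y_{t+1})^\epsilon,$$

whence $z_T\le B(J/Y_T)^\epsilon$. Moreover, $Y_{t+1}^2-Y_t^2\ge2y_tY_t\ge2z_T/B$, whence $Y_T^2\ge2Tz_T/B$. Therefore $z_T^{1+\epsilon/2}\le B\{BJ^2/(2T)\}^{\epsilon/2}$. □

**3. Power series mixtures.** In this section $\mathcal X=\mathbb Z_+$ and

$$\pi_\theta(x)=a_x\theta^x/Z(\theta),\qquad Z(\theta)=\sum_{x\ge0}a_x\theta^x,$$

where $a_x>0$, $a_0=1$ and the series has radius of convergence $R$. We let $\nu$ be the uniform distribution on $[a,b]$, with $0\le a<b<R$. We consider the two cases covered by Corollaries 1 and 2 of [25].

(A2) Either $a_x=1/x!$ (the Poisson case), or $R<\infty$ and $a_{x+l}\le c_0a_xa_l$ for some $c_0$ and all $x,l$.

The second case includes the negative binomial distributions. Iterating its inequality shows that $c_0a_x\ge R^{-x}$; see [25], Section 5.3. In the Poisson case $a_{x+l}\le a_xa_l$.

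3.1. *Approximation classes.* Fix $L\ge2$ with $1/L<b-a$. Let $\mathcal F_L$ be the set of densities $f\le L$ which, if $R<\infty$, also satisfy $f\ge1/L$ on $[b-1/L,b]$. Since EM acts multiplicatively, we measure smoothness by

$$\Delta_m(f)=\inf\{K(f,e^v):v\text{ a polynomial of degree less than }m\}.$$

This is the approximation error studied by Barron and Sheu [2]. The analogue of the approximation classes of [25] is

$$\mathcal C(\alpha,M)=\{f\in\mathcal F_L:\Delta_m(f)\le Mm^{-2\alpha}\text{ for all }m\ge1\}.$$

By Jackson's theorem, if $L$ and $M$ are large enough, this class contains all densities whose logarithm lies in a given Hölder ball of order $\alpha$.

3.2. *An oracle inequality and minimax rates.* If $R<\infty$, let $\eta_n=\eta$ be any fixed number in $(0,1)$. In the Poisson case, let $\eta_n=(\log\log n)^{-1/2}$.

THEOREM 2. *Assume* (A2) *and fix $k\ge1$. There are constants $c,C>0$ such that, for all large $n$ and all $f\in\mathcal F_L$, the following holds with probability at least $1-Cn^{-\eta_n/4}$. For all $1\le t\le n^{1-\eta_n}$ and all $m\ge1$,*

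$$K(f,\hat f_t)\le\Delta_m(f)+C\big\{(J_m^2/t)^c+m^{-k}+(\log n)^{-k}\big\}.$$

*Here $J_m^2=C^m$ if $R<\infty$, and $J_m^2=C^mm!$ in the Poisson case.*

REMARK. In the Poisson case $f$ may be any density bounded by $L$. In particular, its support within $[a,b]$ need not be known.

COROLLARY 1. *Let $\alpha>1/2$ and $M>0$. If $R<\infty$, put $\ell_n=\log n$; in the Poisson case, put $\ell_n=\log n/\log\log n$. Let $t_n=\lfloor n^{1-\eta_n}\rfloor$. There are constants $0<M_-<M_+$ such that*

$$\lim_{n\to\infty}\ \sup_{f\in\mathcal C(\alpha,M)}\mathbb P_f\{K(f,\hat f_{t_n})>M_+\ell_n^{-2\alpha}\}=0,$$

$$\liminf_{n\to\infty}\ \inf_{\tilde f}\sup_{f\in\mathcal C(\alpha,M)}\mathbb P_f\{K(f,\tilde f)\ge M_-\ell_n^{-2\alpha}\}\ge1/2,$$

*where the infimum is over all density-valued estimators. In the Poisson case this holds for any $M_-<M<M_+$, so that $\hat f_{t_n}$ is asymptotically minimax, constant included.*

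REMARK. The stopping time does not depend on $\alpha$, $M$ or $L$.

PROOF OF COROLLARY 1. For the upper bound, apply Theorem 2 with $k>2\alpha$ and a small $\epsilon>0$. Take $m=\lfloor\epsilon\ell_n\rfloor$ if $R<\infty$, and $m=\lfloor(1-\epsilon)\ell_n\rfloor$ in the Poisson case. In both cases $J_m^2/t_n$ is bounded by a negative power of $n$.

For the lower bound we adapt the two-point construction of [12, 25]. Let $g$ be the Legendre polynomial of degree $m$ on $[a,b]$, scaled so that $\int g^2d\nu=2(1-\epsilon)Mm^{-2\alpha}$. Then $\|g\|_\infty\lesssim m^{1/2-\alpha}\to0$. The densities $f_\pm=1\pm g$ thus satisfy

$$K(f_\pm,1)\sim(1-\epsilon)Mm^{-2\alpha}.$$

This gives $\Delta_j(f_\pm)\le Mj^{-2\alpha}$ for $j\le m$ when $m$ is large. If $im<j\le(i+1)m$ with $i\ge1$, the Taylor polynomial of order $i$ of $\log(1\pm g)$ gives

$$\Delta_j(f_\pm)\le Cm^{-2\alpha}\|g\|_\infty^{2i}\le Mj^{-2\alpha}$$

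for large $m$, uniformly in $i$. Hence $f_\pm\in\mathcal C(\alpha,M)$.

By orthogonality, $\sum_x|\pi_{f_+}(x)-\pi_{f_-}(x)|$ is at most twice the uniform error in approximating $\theta\mapsto\pi_\theta\in l^1$ by polynomials of degree less than $m$. This map is analytic near $[a,b]$, so the error decreases geometrically. It is $o(1/n)$ for $m=\lceil C\log n\rceil$. In the Poisson case the $m$th derivative of the map has norm at most $2^m$, so the error is at most $(2b)^m/m!$. This is $o(1/n)$ for $m=\lceil(1+\epsilon)\ell_n\rceil$. With these choices, the total variation distance between the two sample distributions tends to zero. Finally, every density $\tilde f$ satisfies

$$K(f_+,\tilde f)+K(f_-,\tilde f)=K(f_+,1)+K(f_-,1)+2K(1,\tilde f).$$

So for every sample one of the two losses is at least $(1-\epsilon+o(1))Mm^{-2\alpha}$, which proves the claim. □

3.3. *Proof of Theorem 2.* We first verify (A1).

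LEMMA 2. *Let $0<b_1<b$ and $\kappa=b/b_1$, with $b\kappa^4<R$. Suppose that $f\le L$ and $\int_{b_1}^bf\,d\nu\ge c_1>0$. Then* (A1) *holds, $\lambda_g(x)\lesssim\kappa^x$ for $g\in\mathcal G$, and $\|\Pi h\|_{C^k}\lesssim\|h\|_\pi$ for each $k$. The constants are uniform in $f$.*

PROOF. For $g\in\mathcal G$ we have $K(f,g)\le\log L+1$. The data processing inequality then gives $\int_{b_1}^bg\,d\nu\gtrsim1$. Write $\pi_g(x)=a_x\mu_g(x)$, where $\mu_g(x)=\int\theta^x(g/Z)\,d\nu$. Chebyshev's association inequality gives

$$b_1^l\lesssim\frac{\mu_g(l)}{\mu_g(0)}\le\frac{\mu_g(x+l)}{\mu_g(x)}\le b^l .$$

This applies to $g=f$ as well. Consequently,

$$\lambda_g(0)\le Z(b),\qquad\lambda_g(x+l)\lesssim\kappa^l\lambda_g(x),\qquad\pi(x+l)\lesssim a_lb^l\pi(x).$$

In particular $\lambda_g(x)\lesssim\kappa^x$. Let $x_1$ be the first $x$ with $\lambda_g(x)>2$. For $x<x_1$ we have $\pi(\lambda_g-1)^2\lesssim(\sqrt\pi-\sqrt{\pi_g})^2$. If $x_1$ is finite, then $\lambda_g(x_1)\lesssim1$, and

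$$\sum_{x\ge x_1}\pi(x)\lambda_g(x)^2\lesssim\pi(x_1)Z(b\kappa^2)\lesssim\Big(\sqrt{\pi(x_1)}-\sqrt{\pi_g(x_1)}\Big)^2 .$$

This proves (A1). Finally, $|\partial_\theta^k\pi_\theta(x)|\lesssim(1+x)^ka_xb^x$ and $\pi(x)\gtrsim a_xb_1^x$. Hence $\|\partial_\theta^k\pi_\theta/\pi\|_\pi\lesssim1$, and the last assertion follows from the Cauchy–Schwarz inequality. □

*Step 1: The noise level.* Let $p$ be the empirical mass function and put

$$\varepsilon^2=\sum_x\kappa^{2x}(p(x)-\pi(x))^2/\pi(x).$$

Let $x_n$ be the least integer with $\sum_{x>x_n}a_xb^x\le n^{-2}$. Then $x_n\lesssim\ell_n$. In the Poisson case take $b_1=a+(b-a)/(2L)$. If $R<\infty$, take $b_1$ close enough to $b$, depending on $\eta$. In both cases Lemma 2 applies uniformly on $\mathcal F_L$, and $(x_n+1)\kappa^{2x_n}\le n^{\eta_n/4}$ for large $n$.

The terms of $\varepsilon^2$ with $x\le x_n$ thus have total expectation at most $n^{\eta_n/4-1}$. With probability at least $1-1/n$, no observation exceeds $x_n$. The remaining terms then sum to at most $Z(b\kappa^4)^{1/2}/n$, by the Cauchy–Schwarz inequality. By Markov's inequality, $\varepsilon^2\le n^{\eta_n/2-1}$ with the stated probability. We work on this event, with the notation of Section 2 for the run driven by $p$.

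*Step 2: Descent.* Put $y_t^2=e_t^2+\varepsilon^2$, and suppose that $\hat f_t\in\mathcal G$. Write $w_t=\bar w+\xi$, with $\bar w=\Pi(\pi/q_t)$ and $\xi=\Pi((p-\pi)/q_t)$. By Lemma 2,

$$\|r_t\|_\pi\lesssim y_t,\qquad\|w_t-1\|_{C^k}\lesssim y_t,\qquad\|\xi\|_\infty\lesssim\varepsilon .$$

The term $x=0$ alone gives $w_t\ge p(0)/Z(b)\gtrsim1$. Also,

$$\Big|\int f\xi\,d\nu\Big|=\Big|\sum_x(p-\pi)(\pi/q_t-1)\Big|\lesssim\varepsilon e_t.$$

By concavity, $\log w_t\ge\log\bar w+\xi/w_t$. Integrating against $f$ and using (3), we obtain

$$D_t-D_{t+1}\ge e_t^2-C\varepsilon y_t\ge y_t^2/2-C'\varepsilon^2 .$$

This is the first part of (6), with $\delta=C'\varepsilon^2$. For $t\le n^{1-\eta_n}$ and large $n$, we have $t\delta\le(\log n)^{-k}\le1$. By induction, $\hat f_t\in\mathcal G$ throughout this range, and $\sum_{j<t}y_j^2\lesssim1$. Since $\log w-w+1$ is $(w-1)^2$ times a smooth function of $w>0$, it follows that

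$$\|\Psi_t\|_{C^k}\lesssim\sum_{j<t}y_j^2\lesssim1.$$

*Step 3: Comparison with polynomials.* Choose $v$ of degree less than $m$ with $K(f,e^v)\le\Delta_m(f)+m^{-k}$. This quantity is at most $\log L+1$. The set $\{f\ge1/2\}$ has measure at least $1/(2L)$, and on it the integrand of $K(f,e^v)$ is at least $c|v|-C$. Hence $|v|\lesssim1$ on a set of measure at least $1/(4L)$. By the Remez inequality ([4], Section 5.1), $\|v\|_\infty\le C^m$.

By Jackson's theorem, $\Psi_t$ is uniformly within $Cm^{-k}$ of a polynomial $v_t$ of degree less than $m$. The polynomial $v-v_t$ is bounded by $C^m$ on $[a,b]$, so its coefficients are bounded by $C^m$ for a larger $C$.

Now $\theta^j=\Pi h_j(\theta)$ for $h_j(x)=\mathbf 1(x\ge j)\,a_{x-j}/a_x$. If $R<\infty$, then

$$\|h_j\|_\pi^2\le c_0(bR)^j\sum_la_l^2(bR)^l\le C^{j+1}.$$

In the Poisson case, $\sum_xh_j(x)^2\pi_\theta(x)=\sum_{i\le j}\binom ji^2i!\,\theta^{2j-i}\le C^jj!$. Thus $v-v_t=\Pi h$ for some $h$ with $\|h\|_\pi\le J_m$. By (2), (4) and (A1),

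$$\begin{aligned}D_t&\le\Delta_m(f)+Cm^{-k}+\sum_x(\rho_t-h)(q_t-\pi)\\&\le\Delta_m(f)+Cm^{-k}+Cy_t\Big(J_m+\sum_{j<t}y_j\Big).\end{aligned}$$

This is the second part of (6), and Lemma 1 completes the proof. □

**4. Deconvolution.** We now take $\Theta=\mathcal X=\mathbb R^d/\mathbb Z^d$, with $\nu$ and $\zeta$ Lebesgue measure. We write $\|\cdot\|_s$ for the norm of the Sobolev space $H^s$, so that $\|\cdot\|_0$ is the $L^2$ norm. For $\alpha>d/2$, let

$$\mathcal S(\alpha,L)=\{f\text{ a density}:\|\log f\|_\alpha\le L\}.$$

Until Section 4.6 we make the following assumption.

(A3) The kernel $\pi_\theta(x)$ is positive and continuous. For some $\beta>d$, the operator $\Pi$ is an isomorphism from $H^s$ onto $H^{s+\beta}$ for every real $s$.

By duality, $g\mapsto\pi_g$ has the same mapping property. For a convolution kernel $\pi_\theta(x)=\varphi(x-\theta)$, the mapping property means that the Fourier coefficients satisfy $|\varphi^*(k)|\asymp(1+|k|)^{-\beta}$. Examples with $d=1$ are wrapped Laplace errors and wrapped gamma errors with shape larger than one. Translation invariance is not required.

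4.1. *Minimax MISE rates.* Put

$$T_n(\alpha)=n^{2\beta/(2\alpha+2\beta+d)},\qquad\omega=\frac{2\beta+d}{4\beta}.$$

THEOREM 3. *Assume* (A3), *and let $\alpha>d/2$ and $L>0$. The following assertions hold uniformly over $f\in\mathcal S(\alpha,L)$.*

(a) *For all $t\ge1$, $\|f_t-f\|_0^2\lesssim t^{-\alpha/\beta}$.*

(b) *For $1\le t\le T_n(\alpha)$, $\mathbb E_f\|\hat f_t-f_t\|_0^2\lesssim t^{2\omega}/n$.*

(c) *For $t=\lfloor T_n(\alpha)\rfloor$,*

$$\mathbb E_f\|\hat f_t-f\|_0^2\lesssim n^{-2\alpha/(2\alpha+2\beta+d)},$$

*and this is the minimax rate over $\mathcal S(\alpha,L)$.*

REMARK. There is no upper restriction on $\alpha$. The algorithm thus exploits smoothness of every order, while each iterate is a probability density.

The stopping time can be chosen by Lepskii's method [17]. Fix $\alpha_0>d/2$, and let $I_n$ be the set of integers between $\exp\sqrt{\log n}$ and $T_n(\alpha_0)$. Define

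$$\hat t=\min\{t\in I_n:\|\hat f_t-\hat f_j\|_0\le C_*j^\omega n^{-1/2}\text{ for all }j\in I_n,\ j\ge t\}.$$

COROLLARY 2. *Let $C_*$ be large enough, depending only on the kernel, $\alpha_0$ and $L$. Then $\hat f_{\hat t}$ attains the minimax MISE rate over $\mathcal S(\alpha,L)$ for every $\alpha>\alpha_0$.*

The proofs occupy Sections 4.2–4.5. Throughout, we fix $\iota>0$ with $4\iota<\min(\alpha-d/2,\beta-d)$ and put

$$\sigma=d/2+\iota,\qquad\sigma_1=d/2+3\iota,\qquad\tau=\beta-\sigma,\qquad\eta=\iota/\beta .$$

Then $\sigma<\tau$ and $\sigma_1<\min(\alpha,\beta)$. By (A3), all mixtures $\pi_g$ and all multipliers in (1) are bounded above and away from zero.

4.2. *Linearization.* We begin with a crude bound for one step of the algorithm. For a probability measure $P$ and a density $g$, put $W(P,g)=\log\Pi(P/\pi_g)$.

LEMMA 3. *We have $\|W(P,g)\|_\tau\lesssim1$ and*

$$\|W(P,g)-W(P',g')\|_\tau\lesssim\|P-P'\|_{-\sigma}+\|g-g'\|_{L^1}.$$

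PROOF. Finite measures embed in $H^{-\sigma}$. Hence $g\mapsto1/\pi_g$ is bounded and Lipschitz from the densities in $L^1$ to $H^\tau$. Elements of $H^\tau$ multiply $H^{-\sigma}$ boundedly, and $\Pi$ maps $H^{-\sigma}$ to $H^\tau$. It remains to compose with the logarithm, as in the Appendix. □

In the coordinate $u=\log(g/f)$, a noise-free step reads $u\mapsto u+\Phi(u)$, where

$$\Phi(u)=\log\Pi(\pi/\pi_{fe^u}).$$

The derivative of $\Phi$ at zero is $-A$, where $Au=\Pi(\pi_{fu}/\pi)$. Put $S=I-A$.

LEMMA 4. (i) *For $i\in\{0,1\}$, $j\ge0$ and $0\le s'\le s\le\max(\alpha,2\beta)$,*

$$\|S^jA^iu\|_{s'}\lesssim(j+1)^{-i-(s-s')/(2\beta)}\|u\|_s.\tag{7}$$

(ii) *On a fixed neighborhood of zero in $H^\sigma$ we can write $\Phi(u)=-Au+AN(u)$, where*

$$\|N(u)\|_s\lesssim\|u\|_\sigma\|u\|_s\qquad\text{for }0\le s\le\alpha,\tag{8}$$

$$\|N(u)-N(u')\|_s\lesssim(\|u\|_\sigma+\|u'\|_\sigma)\|u-u'\|_s\qquad\text{for }0\le s\le\sigma.\tag{9}$$

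PROOF. We have $\int fu'Au=\int\pi_{fu}\pi_{fu'}/\pi$. Thus $A$ is self-adjoint on $L^2(f)$, and $0\le A\le I$ by the Cauchy–Schwarz inequality. The functions $f^{\pm1}$ are bounded in $H^\alpha$, and $\pi^{\pm1}$ are bounded in $H^{\alpha+\beta}$. Hence $A$ is an isomorphism from $H^s$ onto $H^{s+2\beta}$ for $0\le s\le\alpha$.

With $k=\lceil\alpha/(2\beta)\rceil$, it follows that $A^k$ is an isomorphism from $L^2$ onto $H^{2k\beta}$. Interpolation of Hilbert scales gives

$$\|u\|_s\asymp\|A^{-s/(2\beta)}u\|_{L^2(f)}\qquad\text{for }0\le s\le2k\beta.$$

Now (7) follows from the spectral theorem, because $\sup_{0\le x\le1}x^r(1-x)^j\lesssim(j+1)^{-r}$ for each $r\ge0$.

For (ii), note that $\Phi$ is the composition of the five maps

$$u\mapsto e^u-1,\qquad u\mapsto\pi_{fu}/\pi,\qquad u\mapsto-\frac u{1+u},\qquad\Pi,\qquad u\mapsto\log(1+u).$$

The second and fourth are linear, and each gains $\beta$ derivatives. Each of the other three is $\pm u$ plus a function vanishing to second order at zero. Apply (14) and (15) of the Appendix to these three remainders, in $H^s$, $H^{s+\beta}$ and $H^{s+2\beta}$ respectively. In (15), take $s_0=\sigma$, $\sigma+\beta$ and $\sigma+2\beta$. This bounds $\Phi(u)+Au$ and its increments in $H^{s+2\beta}$ by the right-hand sides of (8) and (9). Finally, apply $A^{-1}$. □

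4.3. *Approach to the solution.* Lemma 4 is useful only near $f$ in a norm stronger than the uniform norm. Theorem 1 does not bring the iterates there, but the following result does. Its proof views $\rho_t$ as a dual variable, as in the analysis of dual gradient methods [15]. Here the metric changes with $t$, and the remainder $\Psi_t$ has to be absorbed.

PROPOSITION 1. *As $T\to\infty$, $\|\log(f_T/f)\|_{\sigma_1}\to0$ uniformly over $\mathcal S(\alpha,L)$.*

PROOF. Since the kernel is bounded above and below, $\|r_t\|_0\asymp\|\pi-q_t\|_0\asymp e_t$. Hence $\|w_t-1\|_\beta\lesssim e_t$, and (14) gives $\|\log w_t-w_t+1\|_\beta\lesssim e_t^2$. By (5), $\Psi_t$ converges in $H^\beta$, and

$$\|\Psi_\infty-\Psi_t\|_\beta\lesssim\sum_{j\ge t}e_j^2\le D_t\le D_0\lesssim1.\tag{10}$$

Next we control the change of metric. By (5) and Pinsker's inequality,

$$k_t:=\|q_{t+1}/q_t-1\|_\infty\lesssim\|f_{t+1}-f_t\|_{L^1}\lesssim(e_t^2-e_{t+1}^2)^{1/2}.$$

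Also $\sum_t(t+1)(e_t^2-e_{t+1}^2)\le\sum_te_t^2\lesssim1$. The Cauchy–Schwarz inequality therefore yields, for $T\ge2$,

$$\Lambda_T:=\prod_{t<T}(1+k_t)\le\exp(C\sqrt{\log T}).$$

Fix $T$, and put $m=T^{1/(2\beta)}$ and $\alpha'=\min(\alpha,\beta)$. Let $v$ be the part of the Fourier series of $\log f$ with frequencies at most $m$. Then

$$\|v\|_\beta\lesssim m^{\beta-\alpha'},\qquad\|\log f-v\|_s\lesssim m^{s-\alpha'}\quad(0\le s\le\alpha'),\qquad K(f,e^v)\lesssim m^{-2\alpha'}.$$

Define $h$ by $\Pi h=v-\Psi_\infty$, and put $E_t=\int(\rho_t-h)^2q_t$. Then $E_0\lesssim m^{2\beta-2\alpha'}$, and (2) gives

$$\Pi(\rho_t-h)=(\log f_t-v)+(\Psi_\infty-\Psi_t).\tag{11}$$

Since $r_tq_t=\pi-q_t$,

$$\int(\rho_{t+1}-h)^2q_t=E_t+2\int(f-f_t)\,\Pi(\rho_t-h)+\int r_t^2q_t .$$

We insert (11) in the middle integral. By (4), its first term contributes at most $K(f,e^v)-D_t$. By (10) and $\|f-f_t\|_{-\beta}\lesssim e_t$, its second term contributes at most $CD_te_t\le D_t/2+C'e_t^2$. Therefore

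$$E_{t+1}\le(1+k_t)\big(E_t-D_t+Cm^{-2\alpha'}+Ce_t^2\big).$$

Divide by $\Lambda_{t+1}$ and sum over $t<T$. Since $D_t$ is nonincreasing, we obtain

$$E_T+TD_T\lesssim\Lambda_Tm^{2\beta-2\alpha'}.$$

Let $u=\log(f_T/f)$ and $U=1+\|u\|_{\sigma_1}$. We have $D_T=\int f(e^u-1-u)\gtrsim\|u\|_0^2/(1+\|u\|_\infty)$. Together with (10) and (11), this gives

$$\|\log f_T-v\|_0\lesssim(\Lambda_TU)^{1/2}m^{-\alpha'},\qquad\|\log f_T-v\|_\beta\lesssim\Lambda_T^{1/2}m^{\beta-\alpha'}.$$

Interpolating, and adding the bound on $\log f-v$, we find

$$\|u\|_{\sigma_1}\lesssim\Lambda_T^{1/2}m^{\sigma_1-\alpha'}(1+\|u\|_{\sigma_1})^{1/2}.$$

As $\sigma_1<\alpha'$, the factor $\Lambda_T^{1/2}m^{\sigma_1-\alpha'}$ tends to zero. □

4.4. *Proof of Theorem 3.* Let $\delta>0$ be a small constant, to be fixed below. By Proposition 1, there is a time $t_0$, independent of $f$, such that $u_t=\log(f_{t_0+t}/f)$ satisfies $\|u_0\|_{\sigma_1}\le\delta$. Each noise-free step maps a bounded set of log-densities in $H^\alpha$ to another such set. Hence $\|u_0\|_\alpha\lesssim1$.

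We start with (a). By Lemma 4, as long as the iterates remain in its neighborhood,

$$u_t=S^tu_0+\sum_{j<t}S^{t-1-j}AN(u_j).$$

For $s\in\{\sigma_1,\alpha\}$, define $|u|_{s,t}=\|u\|_s+(t+1)^{s/(2\beta)}\|u\|_0$. Using $t+1=(t-j)+(j+1)$, we deduce from (7) that

$$|S^tu|_{s,t}\lesssim\|u\|_s,\qquad|S^{t-1-j}Au|_{s,t}\lesssim(t-j)^{-1}|u|_{s,j}.$$

Interpolation gives $\|u_j\|_\sigma\le(j+1)^{-\eta}|u_j|_{\sigma_1,j}$. Thus, by (8),

$$|u_t|_{s,t}\le C\|u_0\|_s+C\sum_{j<t}\frac{|u_j|_{\sigma_1,j}\,|u_j|_{s,j}}{(t-j)(j+1)^\eta},$$

where $C$ does not depend on $\delta$. The sums $\sum_{j<t}(t-j)^{-1}(j+1)^{-\eta}$ are bounded. For small $\delta$, induction therefore gives $|u_t|_{s,t}\le2C\|u_0\|_s$ for all $t$, first for $s=\sigma_1$ and then for $s=\alpha$. In particular the iterates never leave the neighborhood, and

$$\|u_t\|_\sigma\le2C\delta(t+1)^{-\eta},\qquad\|u_t\|_0\lesssim(t+1)^{-\alpha/(2\beta)}.\tag{12}$$

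This proves (a), the first $t_0$ iterates being bounded.

We turn to (b), for which we may assume that $n$ is large. Put $G=P_n-\pi$ and $\gamma=\|G\|_{-\sigma}$. Since $G$ is an average of bounded, centered, independent elements of $H^{-\sigma}$, we have $\mathbb E\gamma^2\lesssim1/n$. By the bounded differences inequality, the event $\Omega_n=\{\gamma\le n^{-1/2}\log n\}$ fails with probability at most $\exp(-c\log^2n)$.

By Lemma 3, $\log\hat f_t$ has Hölder norm $O(t)$. As $\hat f_t$ integrates to one, its supremum is at most polynomial in $t$. The complement of $\Omega_n$ is therefore negligible, and we work on $\Omega_n$. Lemma 3 also shows that $\|\log\hat f_t-\log f_t\|_\sigma\le C_1\gamma$ for $t\le t_0$, where $C_1$ depends on $t_0$.

Put $\hat u_t=\log(\hat f_{t_0+t}/f)$, $z_t=\hat u_t-u_t$ and $\xi=\Pi(G/\pi)$. A step of (1) adds to $u$ the function

$$\Phi(u)+\log\big(1+e^{-\Phi(u)}\Pi(G/\pi_{fe^u})\big)=:\Phi(u)+\xi+Q(u).$$

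For small $\|u\|_\sigma$, both $e^{-\Phi(u)}-1$ and $1/\pi_{fe^u}-1/\pi$ are $O(\|u\|_\sigma)$ in $H^\tau$. Hence

$$\|\xi\|_\tau\lesssim\gamma,\qquad\|Q(u)\|_\tau\lesssim\gamma(\|u\|_\sigma+\gamma).$$

With $\Xi_t=\sum_{j<t}S^j\xi$, we can write

$$z_t=\Xi_t+S^tz_0+\sum_{j<t}S^{t-1-j}\big\{A\big(N(\hat u_j)-N(u_j)\big)+Q(\hat u_j)\big\}.$$

For $s\in\{0,\sigma\}$, put $\omega_s=1-(\tau-s)/(2\beta)$, so that $\eta<\omega_s<1$. By (7), $\|\Xi_t\|_s\lesssim\gamma(t+1)^{\omega_s}$. We claim that, for a large constant $C_2$,

$$\|z_t\|_s\le C_2\gamma(t+1)^{\omega_s}\qquad\text{for }s\in\{0,\sigma\}\text{ and }t\le T_n(\alpha).$$

Suppose that this holds at all times $j<t$. By the choice of $\iota$,

$$\omega_\sigma+\eta=\frac{\beta+d+4\iota}{2\beta}<\frac{2\alpha+2\beta+d}{4\beta},$$

so $\gamma\,T_n(\alpha)^{\omega_\sigma+\eta}\to0$ on $\Omega_n$. Together with (12), this gives $\|u_j\|_\sigma+\|\hat u_j\|_\sigma+\gamma\le C\delta(j+1)^{-\eta}$ for $j<t$ and large $n$. By (7) and (9),

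$$\begin{aligned}\|z_t-\Xi_t\|_s&\le CC_1\gamma+C\delta\gamma\sum_{j<t}\Big\{C_2\frac{(j+1)^{\omega_s-\eta}}{t-j}+\frac{(t-j)^{\omega_s-1}}{(j+1)^\eta}\Big\}\\&\le CC_1\gamma+C\delta(C_2+1)\gamma(t+1)^{\omega_s-\eta}\log(t+2).\end{aligned}$$

Here $C$ depends neither on $\delta$ nor on $C_2$. Choosing first $\delta$ small and then $C_2$ large closes the induction. Since $\omega_0=\omega+\eta/2$, the last display also yields

$$\|z_t-\Xi_t\|_0\lesssim\gamma(t+1)^{\omega-\eta/4}.\tag{13}$$

It remains to bound $\Xi_t$. It is the centered sample mean of

$$V_t(x)=\sum_{j<t}S^j\,\Pi\delta_x/\pi(x),$$

where $\delta_x$ is the Dirac mass at $x$. Split $\delta_x$ at frequency $m=t^{1/(2\beta)}$. The low part has $L^2$ norm $O(m^{d/2})$, and the high part has $H^{-\beta}$ norm $O(m^{d/2-\beta})$. By (7),

$$\|V_t(x)\|_0\lesssim t^{1/2}m^{d/2}+tm^{d/2-\beta}\lesssim t^\omega .$$

Thus $\mathbb E\|\Xi_t\|_0^2\lesssim t^{2\omega}/n$. On $\Omega_n$ the log-densities are uniformly bounded, so $\|\hat f_{t_0+t}-f_{t_0+t}\|_0\lesssim\|z_t\|_0$. Now (13) and $\mathbb E\gamma^2\lesssim1/n$ prove (b).

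The upper bound in (c) follows from (a) and (b). For the lower bound, let $m=n^{1/(2\alpha+2\beta+d)}$ and consider the densities

$$1+cm^{-\alpha-d/2}\sum_k\pm\phi_k,$$

where $\phi_k$ runs through the real Fourier basis functions with frequencies in $(m,2m]$. For small $c$ they belong to $\mathcal S(\alpha,L)$. By (A3), changing one sign changes the mixture by $O(c^2/n)$ in squared Hellinger distance. Assouad's lemma gives a risk of order at least $m^{-2\alpha}$. □

4.5. *Proof of Corollary 2.* Apply the preceding proof with $\alpha_0$ in place of $\alpha$. Let $\phi$ have unit norm in $L^2(f)$, and put $\psi=\sum_{j<t}S^j\phi$. Then

$$\mathbb E\langle V_t(X_1),\phi\rangle_{L^2(f)}^2=\langle A\psi,\psi\rangle_{L^2(f)}\le t .$$

By Talagrand's inequality [5], with probability at least $1-e^{-x}$,

$$\|\Xi_t\|_0\lesssim t^\omega n^{-1/2}+(tx/n)^{1/2}+t^\omega x/n .$$

Take $x=\log^2n$, use (13), and recall that $\omega>1/2$. For large $C_*$ we obtain

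$$\|\hat f_t-f_t\|_0\le C_*t^\omega n^{-1/2}/4\qquad\text{for all }t\in I_n,$$

outside an event whose probability is smaller than any power of $1/n$. As before, that event is negligible.

Now let $f\in\mathcal S(\alpha,L)$ with $\alpha>\alpha_0$. By Theorem 3(a), for large $n$ there is $t_*\in I_n$, of order $T_n(\alpha)$, such that $\|f_t-f\|_0\le C_*t_*^\omega n^{-1/2}/4$ for all $t\ge t_*$. The triangle inequality gives $\hat t\le t_*$. Hence $\|\hat f_{\hat t}-f\|_0\le\frac32C_*t_*^\omega n^{-1/2}$, which is of the required order. □

4.6. *Supersmooth kernels.* We finally drop (A3). Let $\pi_\theta(x)=\varphi(x-\theta)$, where $\varphi$ is positive and, for some $r,c_1,c_2>0$,

$$\exp(-c_1|k|^r)\lesssim|\varphi^*(k)|\lesssim\exp(-c_2|k|^r).$$

Wrapped Gaussian errors correspond to $r=2$.

THEOREM 4. *Let $\alpha>d/2$ and $T=\lfloor n^\epsilon\rfloor$, with $0<\epsilon<1/2$. Then*

$$\sup_{f\in\mathcal S(\alpha,L)}\mathbb E_fK(f,\hat f_T)\lesssim(\log n)^{-2\alpha/r},$$

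*and this is the minimax rate.*

PROOF. Put $\gamma=\|P_n-\pi\|_{-d}$. Since $K(f,\hat f_T)\lesssim T$ for every sample, we may again assume that $\gamma\le n^{-1/2}\log n$. Let $q_t=\pi_{\hat f_t}$ and $D_t=K(f,\hat f_t)$. Define $r_t=\pi/q_t-1$, and then $w_t$, $e_t$, $\rho_t$ and $\Psi_t$ as in Section 2. As the kernel is bounded above and below, $\|r_t\|_0\asymp\|\pi-q_t\|_0\asymp e_t$.

The functions $\pi_\theta/q_t$ are uniformly bounded in $H^d$. Hence, in the uniform norm,

$$\log(\hat f_{t+1}/\hat f_t)=\log w_t+O(\gamma),\qquad\log\hat f_t=\Pi\rho_t+\Psi_t+O(t\gamma).$$

By (3), the first part of (6) holds with $y_t=e_t$ and $\delta=C\gamma$. Thus $\sum_{t<T}e_t^2\lesssim1$. By (14), $\Psi_t$ is then bounded in every Sobolev space for $t\le T$.

Let $v$ and $v_t$ be the Fourier truncations of $\log f$ and $\Psi_t$ at frequency $m$. Then $K(f,e^v)+\|\Psi_t-v_t\|_\infty\lesssim m^{-2\alpha}$. Moreover, $v-v_t=\Pi h$ with $\|h\|_0\le J:=C\exp(c_1m^r)$. Inequality (4) gives the second part of (6), with $\Delta=C(m^{-2\alpha}+T\gamma)$. The upper bound follows from Lemma 1, on taking $m=(c\log n)^{1/r}$ with $c$ small.

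For the lower bound, apply the two-point argument of Corollary 1 to $1\pm cm^{-\alpha}\phi$. Here $\phi$ is a real Fourier basis function of frequency $m=\lceil(C\log n)^{1/r}\rceil$, and $C$ is so large that the two mixtures are $o(1/n)$ apart in $L^1$. □

**5. Open problems.** Three restrictions of our results deserve mention.

5.1. *Unbounded kernels.* The condition $\beta>d$ excludes emission tomography. There the data must be binned or smoothed before (1) produces bounded iterates, and the proof of Proposition 1 no longer controls the change of metric. We also do not know whether Theorem 1 holds without (A1).

5.2. *Zeros and boundaries.* Theorem 2 allows $f$ to vanish, but Theorem 3 does not. Zeros of $f$ destroy the identification of the powers of $A$ with the Sobolev scale, and a boundary of $\Theta$ may do the same. The rate of the stopped algorithm in these cases is unknown to us.

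5.3. *Stopping by cross-validation.* The rule of Corollary 2 involves a constant that we have not made explicit. It would be useful to know whether maximizing the likelihood of held-out observations achieves the same rates.

## APPENDIX

**Sobolev estimates.** The following facts are standard; see [26], Chapters 4 and 5. The periodic case follows by localization. Let $s_0>d/2$. Then $H^{s_0}$ embeds in a Hölder space, finite measures embed in $H^{-s_0}$, and

$$\|uv\|_s\lesssim\|u\|_{s_0}\|v\|_s\quad(|s|\le s_0),\qquad\|uv\|_s\lesssim\|u\|_\infty\|v\|_s+\|u\|_s\|v\|_\infty\quad(s\ge0).$$

Let $u$ and $u'$ take values in a fixed compact interval containing zero. Let $F$ be smooth near this interval, with $F(0)=0$. Then $\|F(u)\|_s\lesssim\|u\|_s$ for $s\ge0$. The identity

$$F(u)-F(u')=(u-u')\int_0^1F'\big(u'+x(u-u')\big)\,dx$$

shows that $F$ acts in a Lipschitz manner on bounded sets of such functions in $H^{s_0}$. If also $F'(0)=0$, the same identity and the product estimates give

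$$\|F(u)\|_s\lesssim\|u\|_\infty\|u\|_s\qquad(s\ge0),\tag{14}$$

$$\|F(u)-F(u')\|_s\lesssim(\|u\|_{s_0}+\|u'\|_{s_0})\|u-u'\|_s\qquad(0\le s\le s_0).\tag{15}$$
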